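\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Adm}{\mathrm{Adm}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\sgn}{\mathrm{sgn}}

\title[Compact quotients of $\SO_0(n,1)$ and contracting maps]{Compact quotients of $\SO_0(n,1)$ and contracting maps between hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

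\begin{document}

\begin{abstract}
We prove that, in every dimension $n\geq 2$, a closed arithmetic hyperbolic manifold of simplest type has a finite cover which maps to any given closed hyperbolic $n$-manifold with nonzero degree and arbitrarily small Lipschitz constant.
It follows that the corresponding lattice virtually has strictly dominated representations into $\SO_0(n,1)$ of nonzero volume, and that the normalized volume can be any small enough rational number.
Strictly dominated representations of nonzero volume were previously known only for $n\leq 4$.
As an application we obtain, for every~$n$, compact quotients of $\SO_0(n,1)$ of nonstandard volume, no finite cover of which deforms to a standard quotient.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq 2$ and let $G=\SO_0(n,1)$ be the group of orientation-preserving isometries of~$\HH^n$.
Throughout the paper, a \emph{lattice} of~$G$ is cocompact and torsion-free, and $j:\Gamma\to G$ denotes the inclusion of a lattice~$\Gamma$.
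A representation $\rho\in\Hom(\Gamma,G)$ has a \emph{volume}
$$\vol(\rho):=\int_{\Gamma\backslash\HH^n} f^*\vol_{\HH^n},$$
where $f:\HH^n\to\HH^n$ is any smooth $(j,\rho)$-equivariant map.
This number is locally constant on $\Hom(\Gamma,G)$ (see \cite{bcg07}) and vanishes when $\rho$ has bounded image.
For $n=2$ it is proportional to the Euler class.

\subsection{Strictly dominated representations}

Write $\lambda(g)$ for the translation length of $g\in G$ in~$\HH^n$, and set
$$C(\rho):=\sup_{\gamma\in\Gamma\smallsetminus\{1\}}\ \frac{\lambda(\rho(\gamma))}{\lambda(j(\gamma))}.$$
The representation $\rho$ is \emph{strictly dominated} (by~$j$) if $C(\rho)<1$.
This holds if $\rho$ is close to the trivial representation, but then $\vol(\rho)=0$.
We are interested in strictly dominated representations of nonzero volume.

For $n=2$ these are well understood.
Salein \cite{sal00} found the first ones.
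Gu\'eritaud--Kassel--Wolff \cite{gkw15} and Deroin--Tholozan \cite{dt16} proved that every non-Fuchsian representation is strictly dominated by a Fuchsian one.
It is also proved in \cite{gkw15} that every Fuchsian representation strictly dominates representations of all nonextremal Euler classes, and Tholozan \cite{tho17} determined the topology of the space of dominated pairs.

For $n\geq 3$ the lattice cannot be deformed, and existence itself is the problem.
It arose from Tholozan's volume formula \cite{tho18}, recalled in Section~\ref{subsec:appl}.
Lakeland and Leininger \cite{ll17} constructed examples for $n=3$ and $n=4$ from compact right-angled polyhedra, which do not exist for $n\geq 5$ (see \cite{pv05}).
To our knowledge no example was known for any $n\geq 5$.
We show that both existence results of \cite{gkw15} have a virtual analogue in all dimensions.
Arithmetic lattices of simplest type, which exist for every~$n$, are defined in Section~\ref{subsec:arith}.

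\begin{theorem}\label{thm:domin}
Let $\Gamma_0$ be an arithmetic lattice of simplest type in~$G$, and let $0<\varepsilon<1$.
\begin{enumerate}
  \item For any lattice $\Delta$ of~$G$ and any $\rho_0\in\Hom(\Delta,G)$, there exist a finite-index subgroup $\Gamma$ of~$\Gamma_0$ and a homomorphism $\phi:\Gamma\to\Delta$ of nonzero degree such that $C(\rho_0\circ\phi)\leq\varepsilon$.
  \item There exists $c>0$ such that, for any rational number $r\in[-c,c]$, some finite-index subgroup $\Gamma$ of~$\Gamma_0$ has a representation $\rho:\Gamma\to\Gamma_0$ with
  $$C(\rho)\leq\varepsilon\quad\text{and}\quad\vol(\rho)=r\,\vol(j).$$
\end{enumerate}
\end{theorem}

The degree of $\phi$ is that of the induced map $\Gamma\backslash\HH^n\to\Delta\backslash\HH^n$, so that $\vol(\rho_0\circ\phi)=\deg(\phi)\,\vol(\rho_0)$.

\subsection{Contracting maps}

Theorem~\ref{thm:domin} rests on the following statement, in which all manifolds are connected and oriented.

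\begin{theorem}\label{thm:contract}
Let $M_0$ and $N$ be closed hyperbolic $n$-manifolds.
Suppose that $M_0$ is arithmetic of simplest type, or that $n=3$.
Then for any $\varepsilon>0$ there exist a finite cover $M$ of~$M_0$ and an $\varepsilon$-Lipschitz map $M\to N$ of nonzero degree.
\end{theorem}

One may take $N=M_0$.
The manifold $M$ then has two maps of nonzero degree to~$M_0$, one a local isometry and the other a strong contraction.

In two respects our results fall short of the two-dimensional theory.
We must pass to finite covers, of uncontrolled degree, and for $n\geq 4$ we only treat arithmetic lattices of simplest type.
Also, we do not know whether $\vol(\rho)/\vol(j)$ can be arbitrarily close to~$1$ for a strictly dominated~$\rho$ when $n\geq 3$.

\subsection{Idea of the proof of Theorem~\ref{thm:contract}}

By a theorem of Gaifullin \cite{gai08}, the manifold $N$ receives a map of nonzero degree from a manifold obtained by reflecting a permutohedron~$P$ in its facets.
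If $P$ were a very large right-angled polyhedron of~$\HH^n$, we would be done.
Instead we build a right-angled hyperbolic manifold with corners $Z$, with complicated topology, whose faces are labeled by those of~$P$.
It has positive degree over~$P$, and its disjoint facets are very far apart.
The truncated distances to the facets then define a very contracting map $Z\to P$.

We construct $Z$ one skeleton at a time.
Given a $k$-dimensional face $F$ of~$P$, the part $B$ of~$Z$ lying over $\partial F$ has to be filled in by a hyperbolic $k$-manifold.
Reflecting $B$ gives a union of orthogonal closed hypersurfaces, which embeds in a closed arithmetic $k$-manifold by subgroup separability.
Cutting this manifold open, we fill in several copies of~$B$, but with both orientations, so that the total degree is zero.
The remedy is that each face of the permutohedron has a mirror symmetry.
We keep the construction invariant under these symmetries, and use them to relabel the copies of $B$ that have the wrong orientation.

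Several ingredients have a history.
Arithmetic manifolds with orthogonal walls come from Millson \cite{mil76} and from the hyperbolization of Charney--Davis \cite{cd95}, and very wide pieces were used by Ontaneda \cite{ont20}.
These constructions produce pieces modeled on a cube or a simplex, and the glued spaces do not in general have constant curvature.
The idea of embedding by separability, cutting, and using an orientation-reversing symmetry comes from the theory of geometric boundaries \cite{lr01,krs18}.
Maps from large right-angled polyhedra onto a fixed polytope appear, in low dimension, in \cite{gai13,ll17}.

\subsection{An application to compact quotients of $\SO_0(n,1)$}\label{subsec:appl}

The group $G\times G$ acts on~$G$ by left and right multiplication, preserving the pseudo-Riemannian Killing metric.
For $n=2$ this is anti-de Sitter geometry, and for $n=3$ it is the geometry of holomorphic Riemannian $3$-manifolds of constant nonzero curvature.
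By \cite{kas08,gk17}, the torsion-free groups acting properly discontinuously and cocompactly on~$G$ are, up to switching the factors, exactly the groups
$$\Gamma^{j,\rho}=\{(j(\gamma),\rho(\gamma))~|~\gamma\in\Gamma\},$$
where $\Gamma$ is a lattice and $\rho$ belongs to the set $\Adm(\Gamma)\subset\Hom(\Gamma,G)$ of strictly dominated representations.
The quotient is \emph{standard} if one of the two factors has bounded image.
Standard quotients can often be deformed into nonstandard ones \cite{gol85,ghy95,kob98}.
Such a deformation does not change the volume, since for a suitable normalization Tholozan \cite{tho18} proved that
\begin{equation}\label{eqn:volume}
\vol(\Gamma^{j,\rho}\backslash G)=\big|\vol(j)+(-1)^n\,\vol(\rho)\big|.
\end{equation}

\begin{corollary}\label{cor:main}
Let $n\geq 2$ and let $\Gamma_0$ be an arithmetic lattice of simplest type in~$G$.
As $\Gamma$ ranges over the finite-index subgroups of~$\Gamma_0$:
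\begin{enumerate}
  \item there are compact quotients $\Gamma^{j,\rho}\backslash G$, with $\Gamma^{j,\rho}$ Zariski-dense in $G\times G$, no finite cover of which can be deformed to a standard quotient;
  \item the ratio $\vol(\Gamma^{j,\rho}\backslash G)/\vol(\Gamma\backslash G)$ takes all rational values in some neighborhood of~$1$;
  \item the number of connected components of $\Adm(\Gamma)$ is unbounded.
\end{enumerate}
For $n=3$, statement \textup{(1)} holds for every lattice~$\Gamma_0$.
\end{corollary}

\subsection{Organization of the paper}

Section~\ref{sec:reminders} collects what we need about arithmetic lattices and the permutohedron.
The manifold $Z$ is constructed in Section~\ref{sec:scaffold}.
Theorems \ref{thm:contract} and~\ref{thm:domin} and Corollary~\ref{cor:main} are deduced in Section~\ref{sec:proofs}.

\section{Reminders and preliminary facts}\label{sec:reminders}

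\subsection{Arithmetic lattices and their walls}\label{subsec:arith}

Let $\K\subset\R$ be a totally real number field other than~$\Q$, with ring of integers~$\OO$.
Consider a quadratic form
$$q=-a_0x_0^2+a_1x_1^2+\dots+a_nx_n^2,\qquad a_i\in\OO,\ a_i>0,$$
such that $q^\sigma$ is positive definite for every embedding $\sigma:\K\to\R$ other than the inclusion.
Let $\langle\cdot,\cdot\rangle$ be its bilinear form and $e_0,\dots,e_n$ the standard basis.
We identify $\HH^n$ with $\{q=-1,\ x_0>0\}$.
The group $\mathrm{O}^+(q,\OO)$ of integral isometries of~$q$ preserving $\HH^n$ is discrete and cocompact.
A lattice is \emph{arithmetic of simplest type} if, up to conjugation, it is commensurable with such a group.
(For $n\geq 4$ the condition $\K\neq\Q$ is forced by cocompactness.)

Fix an integer $\ell\geq 3$.
The principal congruence subgroup $\Lambda^0$ of level~$\ell$ in $\mathrm{O}^+(q,\OO)$ is torsion-free and preserves the orientation.
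For $1\leq i\leq n$, let $\tau_i$ be the reflection changing the sign of~$x_i$, and let $D\simeq(\Z/2)^n$ be the group that the $\tau_i$ generate.
We set
$$\Lambda:=\Lambda^0\rtimes D$$
and denote by $\sgn:\Lambda\to D$ the projection.
A \emph{wall} is a $\Lambda$-translate of one of the hyperplanes $\{x_i=0\}$, $1\leq i\leq n$.
The reflection in any wall belongs to~$\Lambda$.
The following lemma is classical (compare \cite{mil76,cd95}).

\begin{lemma}\label{lem:walls}
Let $R>0$. If $\ell$ is large enough, then any two distinct walls either meet orthogonally or lie at distance $>R$ from each other.
\end{lemma}

\begin{proof}
The walls have normal vectors $u\in\Lambda\cdot e_i$ and $u'\in\Lambda\cdot e_{i'}$, which are congruent to $\pm e_i$ and $\pm e_{i'}$ modulo~$\ell$.
Thus $\langle u,u'\rangle=b+\beta$ with $\beta\in\ell\OO$, where $b=0$ if $i\neq i'$ and $b=\pm a_i$ if $i=i'$.
Let $A$ be an upper bound for all the numbers $|\sigma(a_m)|$.
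The Cauchy--Schwarz inequality for~$q^\sigma$ gives $|\sigma(\beta)|\leq 2A$ for every $\sigma$ other than the inclusion.

If $\beta\neq 0$, then its norm is at least $\ell^{[\K:\Q]}$ in absolute value, hence $|\beta|\geq\ell^{[\K:\Q]}(2A)^{1-[\K:\Q]}$.
For large~$\ell$ we get $|\langle u,u'\rangle|>\sqrt{a_ia_{i'}}\,\cosh R$, so the walls are at distance $>R$.
If $\beta=0$ and $i\neq i'$, they are orthogonal.
If $\beta=0$ and $i=i'$, then equality holds in the Cauchy--Schwarz inequality for~$q^\sigma$, so $u'=\pm u$ and the walls coincide.
\end{proof}

\subsection{Separability and quasi-geodesics}\label{subsec:sep}

We use the following theorem of Bergeron--Haglund--Wise \cite{bhw11} and Haglund--Wise \cite{hw12}.

\begin{theorem}\label{thm:sep}
In a cocompact arithmetic lattice of simplest type acting on~$\HH^k$, every convex cocompact subgroup is an intersection of finite-index subgroups.
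\end{theorem}

For $k=1$ we only apply this to the trivial subgroup of an infinite cyclic group, where it is obvious.

We also use the local-to-global principle for quasi-geodesics \cite[Ch.\,3, Th.\,1.4]{cdp90}.
There are constants $\varrho_0,A_0\geq 1$ such that any $1$-Lipschitz path $\alpha$ in~$\HH^n$ with $d(\alpha(s),\alpha(t))\geq|s-t|/2$ for $|s-t|\leq\varrho_0$ satisfies
\begin{equation}\label{eqn:quasigeod}
d(\alpha(s),\alpha(t))\geq|s-t|/A_0-A_0\quad\text{for all } s,t.
\end{equation}
We may assume $\varrho_0\geq A_0^2$, and we set $R_0:=2(2n+1)^{n+1}\varrho_0$.

\subsection{The permutohedron}\label{subsec:perm}

Let $P\subset\R^{n+1}$ be the convex hull of the points obtained by permuting the coordinates of $(0,1,\dots,n)$.
It is a simple polytope of dimension~$n$.
Its facets $P_S$ are indexed by the nonempty proper subsets $S$ of $\{0,\dots,n\}$, and a family of facets has a common point if and only if the subsets form a chain.
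We give $P_S$ the \emph{color} $|S|\in\{1,\dots,n\}$.
Facets that meet have distinct colors.
For a face $F$ of~$P$, let $c(F)$ be the set of colors of the facets containing~$F$; it has $n-\dim F$ elements.

The symmetric group $\mathfrak{S}_{n+1}$ acts on~$P$ and preserves colors.

\begin{lemma}\label{lem:mirror}
For any face $F$ of positive dimension, some $\theta\in\mathfrak{S}_{n+1}$ preserves $F$ and reverses its orientation.
\end{lemma}

\begin{proof}
The face $F$ corresponds to a chain $\emptyset=S_0\subsetneq S_1\subsetneq\dots\subsetneq S_{m+1}=\{0,\dots,n\}$ with $m<n$.
Some difference $S_{i+1}\smallsetminus S_i$ contains two elements.
Their transposition is a reflection of~$\R^{n+1}$ which preserves $F$ and moves its vertices.
\end{proof}

The standard cubical subdivision identifies $P$ with
\begin{equation}\label{eqn:cubical}
\big\{(t_S)_S\in\textstyle\prod_S[0,1]~\big|~\text{the sets $S$ with $t_S<1$ form a chain}\big\},
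\end{equation}
in such a way that $P_S=\{t_S=0\}$.
We endow $P$ with the resulting piecewise Euclidean path metric.
The \emph{Tomei manifold} is
$$T:=(P\times D)/\!\sim,\qquad (p,w)\sim(p,w\tau_i)\ \text{ if $p$ lies in a facet of color~$i$}.$$
It is a closed $n$-manifold, which we orient by giving $P\times\{w\}$ the sign $\det w$.
The following is a special case of a theorem of Gaifullin \cite{gai08} (see also \cite{gai13}).

\begin{theorem}\label{thm:gaifullin}
For any closed oriented hyperbolic $n$-manifold~$N$, there exist a connected finite cover $\widehat{T}$ of~$T$ and a continuous map $\widehat{T}\to N$ of nonzero degree.
\end{theorem}

Since $\widehat{T}$ is a finite polyhedron, this map can be taken Lipschitz.

\section{Hyperbolic manifolds with corners modeled on the permutohedron}\label{sec:scaffold}

In this section we fix $R\geq R_0$ and a level $\ell$ for which Lemma~\ref{lem:walls} holds.
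For a face $F$ of~$P$ we set
\begin{align*}
\HH_F&:=\{x\in\HH^n~|~x_i=0\text{ for all }i\in c(F)\},\\
O_F&:=\{x\in\HH^n~|~x_i\geq 0\text{ for all }i\in c(F)\},\\
\Lambda_F&:=\{\gamma\in\Lambda~|~\gamma\cdot e_i=e_i\text{ for all }i\in c(F)\},
\end{align*}
and $\Lambda_F^0:=\Lambda_F\cap\Lambda^0$.
The space $\HH_F$ is a copy of $\HH^{\dim F}$, on which $\Lambda_F$ acts faithfully.
If $\dim F\geq 1$, then $\Lambda^0_F$ is a lattice of simplest type, associated with the restriction of~$q$.

The map $E\mapsto c(E)$ is a bijection from the faces containing~$F$ to the subsets of $c(F)$.
We say that $x\in O_F$ has \emph{type}~$E$ if $c(E)=\{i\in c(F)\,|\,x_i=0\}$.
Let $O_F^k$ be the set of points of~$O_F$ whose type has dimension $\leq k$.

\begin{definition}\label{def:scaffold}
A \emph{$k$-scaffold} is a compact Hausdorff space~$Z$, each point of which has a \emph{type}, namely a face of~$P$ of dimension $\leq k$, together with the following data.
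\begin{enumerate}
  \item[(i)] A maximal atlas of type-preserving homeomorphisms from open subsets of~$Z$ onto open subsets of the spaces~$O_F^k$. Near a point of type~$E$, any two charts differ by an element of~$\Lambda_E$.
\end{enumerate}
For $\dim F\leq k$, the set $Z_F$ of points whose type is contained in~$F$ is then a compact hyperbolic manifold with right-angled corners, of dimension $\dim F$.
\begin{enumerate}
  \item[(ii)] For each oriented face $F$ of dimension $\leq k$, an orientation of~$Z_F$, which is reversed together with that of~$F$. A positively oriented vertex gives positively oriented points. If $F'$ is a facet of~$F$ with the boundary orientation, then $Z_{F'}$ has the boundary orientation of~$Z_F$.
\end{enumerate}
\end{definition}

The element of $\Lambda_E$ in (i) is unique, so the changes of charts form a locally constant cocycle with values in~$\Lambda$.
Disjoint unions, finite covers and connected components of $k$-scaffolds are $k$-scaffolds.
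For $\theta\in\mathfrak{S}_{n+1}$ we obtain a $k$-scaffold $\theta Z$ by keeping the space and the charts, replacing each type $F$ by $\theta F$, and transporting orientations by~$\theta$.
This makes sense because $c(\theta F)=c(F)$.

The aim of this section is the following.

\begin{proposition}\label{prop:scaffold}
There exists an $n$-scaffold containing a point whose type is a vertex.
\end{proposition}

We prove an embedding lemma in Section~\ref{subsec:embed}, use it to fill in one face in Section~\ref{subsec:fill}, and conclude by induction in Section~\ref{subsec:induction}.

\subsection{Embedding unions of walls}\label{subsec:embed}

Let $F$ be a face of dimension $k\geq 1$, and $I:=\{1,\dots,n\}\smallsetminus c(F)$.
The \emph{walls of~$\HH_F$} are the $\Lambda_F$-translates of the hyperplanes $\HH_F\cap\{x_i=0\}$ for $i\in I$.
Their normal vectors are among those of Lemma~\ref{lem:walls}, so they too are pairwise orthogonal or at distance $>R$.

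A \emph{wall complex} is a compact Hausdorff space with an atlas of homeomorphisms onto open subsets of sets of the form $\HH_F\cap\bigcup_{i\in J}\{x_i=0\}$, where $\emptyset\neq J\subset I$, such that the changes of charts are locally given by elements of~$\Lambda_F^0$.
These elements are unique, since $\Lambda^0_F$ preserves the orientation of~$\HH_F$.

\begin{lemma}\label{lem:embed}
Any connected wall complex $W$ embeds into a finite cover $V$ of $\Lambda^0_F\backslash\HH_F$, in such a way that the charts of~$W$ extend locally to charts of~$V$.
\end{lemma}

\begin{proof}
Endow the universal cover $\widetilde{W}$ with its path metric~$d_W$.
Let $\dev:\widetilde{W}\to\HH_F$ be the developing map, which is locally injective and $1$-Lipschitz, and let $Q\subset\Lambda_F^0$ be the holonomy group.
The local hyperplanes of~$\widetilde{W}$ fit together into connected hypersurfaces, which we call \emph{sheets}.
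They are complete because $W$ is compact, so $\dev$ maps each sheet isometrically onto a wall.
We first prove that
\begin{equation}\label{eqn:local}
d_W(x,y)\leq\varrho_0\quad\Longrightarrow\quad d_W(x,y)\leq 2\,d(\dev(x),\dev(y)).
\end{equation}

Let $p=\dev(x)$ and $\varrho_m=(2k+1)^m\varrho_0$.
For $m\leq k+1$ we have $2\varrho_m\leq R$, so the walls meeting the closed ball $B(p,\varrho_m)$ are pairwise orthogonal, and there are at most $k$ of them.
Hence there exists $m\leq k$ such that the same walls meet $B(p,\varrho_m)$ and $B(p,\varrho_{m+1})$.
Project $p$ successively onto these walls.
Each projection preserves the other walls and is $1$-Lipschitz, so we reach a point $o$ of their intersection with $d(p,o)\leq k\varrho_m$.
The ball $\mathcal{B}:=B(o,(k+1)\varrho_m)$ contains $B(p,\varrho_0)$ and is contained in $B(p,\varrho_{m+1})$.
In particular, every wall meeting $\mathcal{B}$ passes through~$o$.

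Let $z\in\dev^{-1}(\mathcal{B})$.
Every sheet through~$z$ contains a unique point above~$o$.
This point $\omega(z)$ does not depend on the sheet, since it is the end of the unique lift from~$z$ of the segment $[\dev(z),o]$.
Any point close to~$z$ lies on a sheet through~$z$, so $\omega$ is locally constant on $\dev^{-1}(\mathcal{B})$.

If $d_W(x,y)\leq\varrho_0$, then $x$ and $y$ are joined by a path in $\dev^{-1}(\mathcal{B})$.
They therefore lie on sheets $X$ and $Y$ through the same point $\omega(x)$.
If $X=Y$, then \eqref{eqn:local} is clear.
Otherwise $\dev(X)$ and $\dev(Y)$ are orthogonal, and by uniqueness of lifts $X\cap Y$ maps onto their intersection.
Let $x'\in X\cap Y$ lie above the projection of $\dev(x)$ to $\dev(Y)$.
Both $d_W(x,x')$ and $d_W(x',y)$ are at most $d(\dev(x),\dev(y))$, which proves \eqref{eqn:local}.

By \eqref{eqn:local} and \eqref{eqn:quasigeod}, the map $\dev$ is a quasi-isometric embedding.
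It is injective: if $\dev(x)=\dev(y)$, then $d_W(x,y)\leq A_0^2\leq\varrho_0$, so $x=y$ by \eqref{eqn:local}.
Therefore $Q$ is convex cocompact and $W$ embeds in $Q\backslash\HH_F$.

We finish with Scott's argument \cite{sco78}.
Let $\mathcal{C}\subset\dev(\widetilde{W})$ be a compact set projecting onto~$W$.
Only finitely many $\gamma\in\Lambda_F^0\smallsetminus Q$ satisfy $\gamma\mathcal{C}\cap\mathcal{C}\neq\emptyset$.
By Theorem~\ref{thm:sep}, some finite-index subgroup $\Lambda'$ of~$\Lambda_F^0$ contains $Q$ and none of these elements.
Then $W$ embeds in $V:=\Lambda'\backslash\HH_F$.
\end{proof}

\subsection{Filling in a face}\label{subsec:fill}

We say that a scaffold $Z$ is \emph{prepared} if:
\begin{itemize}
  \item[(a)] it is covered by charts $\varphi$, each endowed with an element $w_\varphi\in D$, such that the maps $w_\varphi\circ\varphi$ differ locally by elements of~$\Lambda^0$;
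  \item[(b)] $\theta Z$ is isomorphic to~$Z$ for all $\theta\in\mathfrak{S}_{n+1}$.
\end{itemize}
Any scaffold can be turned into a prepared one.
Indeed, composing its cocycle with $\sgn$ defines a principal $D$-bundle.
The total space $Z'$ of this bundle is a finite cover on which the bundle is trivial, which is (a).
The disjoint union of all the $\theta Z'$ then satisfies both (a) and~(b).

Let $Z$ be a prepared $(k-1)$-scaffold and $F$ an oriented face of dimension~$k$.
Set
$$B_F:=\bigcup_{E\subsetneq F}Z_E.$$
Near a point of type~$E$, a chart identifies $B_F$ with the boundary of the orthant $O_E\cap\HH_F$ in~$\HH_F$.
Thus $B_F$ is a closed topological $(k-1)$-manifold, and it is oriented by Definition~\ref{def:scaffold}.(ii).
We write $-B_F$ for the same manifold with the same charts and the opposite orientation.

\begin{lemma}\label{lem:fill}
There exist a compact oriented $k$-manifold with corners $C_F$, locally modeled on $(\Lambda_F,\HH_F)$, and an orientation-preserving identification of $\partial C_F$ with $2^{k+1}$ disjoint copies of~$B_F$, with the following property: at any point of type $E\subsetneq F$, the charts of~$B_F$ extend to charts of~$C_F$ with values in $O_E\cap\HH_F$.
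\end{lemma}

\begin{proof}
Write $B=B_F$ and $I=\{1,\dots,n\}\smallsetminus c(F)$.
For $J\subset I$, let $D_J$ be the group generated by the $\tau_i$ with $i\in J$.
For $b\in B$ of type~$E$, let $J(b):=c(E)\smallsetminus c(F)$, which is a nonempty subset of~$I$.
Define
$$W:=(B\times D_I)/\!\sim,\qquad (b,w)\sim(b,w')\ \text{ if } w^{-1}w'\in D_{J(b)}.$$

We claim that $W$ is a wall complex.
Let $\psi=w_\varphi\circ\varphi$ be one of the maps given by~(a), restricted to a small neighborhood of $b$ in~$B$.
The formula
$$[b',ww']\longmapsto ww'\cdot\psi(b')\qquad(w'\in D_{J(b)})$$
defines a homeomorphism from a neighborhood of $[b,w]$ onto an open subset of $\HH_F\cap\bigcup_{i\in J(b)}\{x_i=0\}$, because an orthant is a strict fundamental domain for~$D_{J(b)}$.
Near~$b$, two choices of $\psi$ differ by some $\gamma\in\Lambda^0$ with $\gamma\cdot e_i=\pm e_i$ for all $i\in c(E)$.
Reducing modulo~$\ell$ shows that the signs are~$+$.
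Hence $\gamma$ lies in $\Lambda_F^0$ and commutes with $D_{J(b)}$.
The corresponding charts of~$W$ differ by $w\gamma w^{-1}\in\Lambda_F^0$, which proves the claim.

Applying Lemma~\ref{lem:embed} to each component of~$W$, we embed $W$ in a closed oriented hyperbolic $k$-manifold~$V$, possibly disconnected.
Cut $V$ open along~$W$, that is, take the completion $C$ of $V\smallsetminus W$ for the path metric.
Near $[b,w]$, the complex $W$ cuts $V$ into orthants, and their boundaries are the neighborhoods of $b$ in the copies $B\times\{ww'\}$, for $w'\in D_{J(b)}$.
Therefore $C$ is a compact oriented manifold with corners, with $\partial C=B\times D_I$.
Composing a chart of~$V$ with a suitable element of $D_I\subset\Lambda_F$, we extend $\varphi$ to a chart of~$C$ with values in $O_E\cap\HH_F$.
All other charts at~$b$ extend as well, since $\Lambda_E\subset\Lambda_F$.

Let $C_F:=C\sqcup(-C)$.
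Each component of each of the $2^k$ copies of~$B$ occurs in $\partial C_F$ once with each orientation.
So $\partial C_F$ consists of $2^k$ copies of~$B$ and $2^k$ copies of~$-B$.

Finally, let $\theta$ be given by Lemma~\ref{lem:mirror}.
The part of the scaffold $\theta Z$ lying over $\partial F$ is the space~$B$, with the same charts and the opposite orientation.
By~(b), there is thus an orientation-preserving homeomorphism $-B\to B$ which respects the charts.
We use it to identify the copies of $-B$ in $\partial C_F$ with copies of~$B$.
This changes the types of the points, but the charts only record the sets of colors, which are unchanged.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:scaffold}}\label{subsec:induction}

The set of vertices of~$P$ is a $0$-scaffold.
Let $1\leq k\leq n$, and suppose that $Z$ is a $(k-1)$-scaffold containing a point whose type is a vertex.
We may assume that $Z$ is prepared.

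Take $2^{k+1}$ disjoint copies of~$Z$.
For each $k$-dimensional face~$F$, choose an orientation of~$F$ and attach the manifold $C_F$ of Lemma~\ref{lem:fill} along the $2^{k+1}$ copies of~$B_F$.
Give the interior points of~$C_F$ the type~$F$.
We obtain a compact Hausdorff space~$Z'$, and we check that it is a $k$-scaffold.

At interior points of~$C_F$ we use the charts of~$C_F$.
Let $\varphi$ be a chart of~$Z$ at a point of type~$E$.
For each $k$-dimensional face $F\supset E$, it extends to a chart of~$C_F$ with values in $O_E\cap\HH_F$.
This extension is unique, because an isometry of~$\HH_F$ that fixes an open piece of a hyperplane and preserves its sides is trivial.
The orthants $O_E\cap\HH_F$ are exactly the $k$-dimensional faces of~$O_E$, so these extensions form a type-preserving homeomorphism onto an open subset of~$O_E^k$.
If two charts of~$Z$ differ by $\gamma\in\Lambda_E$, then so do their extensions, by uniqueness.
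This gives (i).
Condition (ii) holds because the identifications of Lemma~\ref{lem:fill} preserve the orientation.
Since $Z'$ still has points whose type is a vertex, the proposition follows by induction.\qed

\section{Contracting maps and dominated representations}\label{sec:proofs}

\subsection{A contracting map to the Tomei manifold}\label{subsec:tomei}

The following is what we retain from Section~\ref{sec:scaffold}.

\begin{proposition}\label{prop:tomei}
Let $R\geq R_0$ and let $\ell$ satisfy Lemma~\ref{lem:walls}.
There exist a lattice $\Gamma_1\subset\Lambda$ and a map $h$ from $M_1:=\Gamma_1\backslash\HH^n$ to~$T$ which has nonzero degree and is $(2\sqrt{n}/R)$-Lipschitz.
Moreover, $M_1$ contains a closed, embedded, cooriented hypersurface whose lifts are walls and whose dual class in $H^1(M_1,\Q)$ is nonzero.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:scaffold} there is a connected $n$-scaffold~$Z$ with $Z_v\neq\emptyset$ for some vertex~$v$.
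Set
$$M_1:=(Z\times D)/\!\sim,\qquad (z,w)\sim(z,w\tau_i)\ \text{ if $z$ has type $E$ and $i\in c(E)$},$$
and orient $Z\times\{w\}$ with the sign $\det w$.
The maps $[z,w]\mapsto w\cdot\varphi(z)$ make $M_1$ a closed oriented manifold locally modeled on $(\Lambda,\HH^n)$.
It is connected because $Z$ has facets of all colors, and it is complete because it is compact.
Thus $M_1=\Gamma_1\backslash\HH^n$ for a lattice $\Gamma_1\subset\Lambda$.

The image $\Sigma_S$ of $Z_{P_S}\times D$ in~$M_1$ is a closed embedded hypersurface whose lifts are walls.
It is cooriented by the exponent of $\tau_{|S|}$ in~$w$.
If $d(\Sigma_S,\Sigma_{S'})\leq R$, then $\Sigma_S$ meets $\Sigma_{S'}$ by Lemma~\ref{lem:walls}.
Some point of~$Z$ then has its type contained in $P_S\cap P_{S'}$, and so $S$ and $S'$ are nested.
Consider the $D$-invariant functions
$$t_S:=\min\Big(1,\ \frac{2}{R}\,d(\cdot,\Sigma_S)\Big)$$
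on~$M_1$.
At any point, the sets $S$ with $d(\cdot,\Sigma_S)\leq R/2$ form a chain.
By \eqref{eqn:cubical}, the $t_S$ therefore define a map $t:Z\to P$, and it satisfies $t^{-1}(P_S)=Z_{P_S}$.
Set $h([z,w]):=[t(z),w]$.
Near any point at most $n$ of the functions $t_S$ are nonconstant, and each is $(2/R)$-Lipschitz.
Hence $h$ is $(2\sqrt{n}/R)$-Lipschitz.

For any face~$F$, the map $t$ sends $(Z_F,\partial Z_F)$ to $(F,\partial F)$.
By Definition~\ref{def:scaffold}.(ii) and the naturality of the boundary map in homology, its degree over $F$ equals its degree over any facet of~$F$.
Descending to the vertex~$v$, we find
$$\deg h=\deg t=\#Z_v>0.$$
In particular, all the $Z_F$ are nonempty.

The facets $P_{\{0\}}$ and $P_{\{1\}}$ are disjoint and have color~$1$.
Join the interiors of the corresponding facets of~$Z$ by a path through the interior of~$Z$.
Together with its image under~$\tau_1$, this path forms a loop in~$M_1$ that crosses $\Sigma_{\{0\}}$ exactly once.
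So the dual class of $\Sigma_{\{0\}}$ is nonzero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:contract}}\label{subsec:proofcontract}

Suppose first that $M_0=\Gamma_0\backslash\HH^n$ is arithmetic of simplest type, with $\Gamma_0$ commensurable with $\mathrm{O}^+(q,\OO)$.
Theorem~\ref{thm:gaifullin} gives a finite cover $\widehat{T}\to T$ and an $L$-Lipschitz map $g:\widehat{T}\to N$ of nonzero degree.
The constant $L$ depends only on~$N$.
Apply Proposition~\ref{prop:tomei} with $R\geq\max(R_0,\,2\sqrt{n}\,L/\varepsilon)$, and set
$$\Gamma:=\Gamma_0\cap h_*^{-1}\big(\pi_1(\widehat{T})\big)\subset\Gamma_1,\qquad M:=\Gamma\backslash\HH^n.$$
Then $M$ is a finite cover of both $M_0$ and~$M_1$.
The map $M\to M_1\to T$ lifts to $\widehat{h}:M\to\widehat{T}$.
This lift has nonzero degree and multiplies the length of any path by at most $2\sqrt{n}/R$.
The map $f:=g\circ\widehat{h}$ is as required.

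Now let $M_0$ be any closed hyperbolic $3$-manifold, and fix a closed arithmetic $3$-manifold $X$ of simplest type.
By a theorem of Sun \cite{sun15}, any closed oriented hyperbolic $3$-manifold has a finite cover with a degree-two map to any given closed oriented $3$-manifold.
Let $u:M_0'\to X$ be such a map, where $M'_0$ covers~$M_0$; we may assume that it is $L'$-Lipschitz for some~$L'$.
By the first case, some finite cover $X'$ of~$X$ has an $(\varepsilon/L')$-Lipschitz map of nonzero degree to~$N$.
We compose it with a lift of~$u$ to a finite cover of~$M_0'$.\qed

\subsection{Folding, and the proof of Theorem~\ref{thm:domin}}\label{subsec:fold}

If there is an $\varepsilon$-Lipschitz, $(j,\rho)$-equivariant map $\HH^n\to\HH^n$, then $C(\rho)\leq\varepsilon$, as one sees by applying the map to the axis of each element.

For statement~(1), choose a smooth map $\HH^n\to\HH^n$ which is equivariant with respect to $\Delta$ and~$\rho_0$.
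By compactness it is $L$-Lipschitz for some $L>0$.
Theorem~\ref{thm:contract} gives an $(\varepsilon/L)$-Lipschitz map $\Gamma\backslash\HH^n\to\Delta\backslash\HH^n$ of nonzero degree, and we let $\phi$ be the induced homomorphism.

For statement~(2), let $f:M\to N$ be the map built in Section~\ref{subsec:proofcontract} for $N=M_0=\Gamma_0\backslash\HH^n$.
The number
$$c:=|\deg f|\ \frac{\vol(M_0)}{\vol(M)}$$
is positive and rational.
We adjust the volume by folding, as is done for surfaces in \cite{gkw15}.

The nonzero cohomology class of Proposition~\ref{prop:tomei} remains nonzero in the finite cover~$M$.
Hence $M$ contains a connected, two-sided, nonseparating hypersurface $\Sigma$ whose lifts are walls.
Cutting $M$ along~$\Sigma$ gives a connected manifold with two totally geodesic boundary components $\Sigma_-$ and~$\Sigma_+$.
Let $m_+,m_-\geq 0$ be integers, not both zero.
Arrange $m_++m_-$ copies of this manifold in a cycle, $m_+$ of them running from $\Sigma_-$ to~$\Sigma_+$, and the other $m_-$ running from $\Sigma_+$ to~$\Sigma_-$ with their orientation reversed.
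Glue consecutive copies by the identity of~$\Sigma$.

The result is a closed, connected, oriented hyperbolic manifold~$M'$.
It is locally modeled on $(\Lambda,\HH^n)$, because the reflections in the walls belong to~$\Lambda$.
Thus $M'=\Gamma'\backslash\HH^n$ with $\Gamma'$ of finite index in~$\Lambda$.
The natural map $M'\to M$ is $1$-Lipschitz and has degree $m_+-m_-$, while $\vol(M')=(m_++m_-)\,\vol(M)$.
Its composition with~$f$ induces a representation $\rho:\Gamma'\to\Gamma_0$ with $C(\rho)\leq\varepsilon$ and
$$\frac{\vol(\rho)}{\vol(j)}=\pm\,c\ \frac{m_+-m_-}{m_++m_-}.$$
Conjugating $\Gamma'$ by $\tau_1$ if necessary, we may fix the sign as we wish.
We obtain in this way every rational number in $[-c,c]$.
Restricting $\rho$ to $\Gamma:=\Gamma'\cap\Gamma_0$ does not change the ratio, which completes the proof.\qed

\subsection{Proof of Corollary~\ref{cor:main}}

Let $\rho$ be a strictly dominated representation induced by a map of nonzero degree between closed hyperbolic manifolds.
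Such a $\rho$ is provided by Theorem~\ref{thm:contract}, for any $\Gamma_0$ if $n=3$.
By \cite{gk17}, the group $\Gamma^{j,\rho}$ acts properly discontinuously and cocompactly on~$G$.
Both $\vol(j)$ and $\vol(\rho)$ are nonzero.
They remain nonzero when we restrict to a finite-index subgroup and when we deform, so neither factor can become bounded.

The image of~$\rho$ is a lattice, because the degree is nonzero.
Thus the Zariski closure of $\Gamma^{j,\rho}$ projects onto both factors.
Since the Lie algebra of~$G$ is simple, this closure is either $G\times G$ or, virtually, the graph of an automorphism of~$G$.
Automorphisms of~$G$ preserve translation lengths, so the second case contradicts $C(\rho)<1$.
This proves~(1).

Statement~(2) follows from Theorem~\ref{thm:domin}.(2) and \eqref{eqn:volume}.

For~(3), apply Theorem~\ref{thm:domin}.(2) to $m$ distinct rational numbers, and restrict the resulting representations to a common finite-index subgroup~$\Gamma$.
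They are strictly dominated and have distinct volumes.
Hence they lie in distinct connected components of $\Hom(\Gamma,G)$, and therefore of $\Adm(\Gamma)$.\qed

\end{document}
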